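\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\Ss}{\mathcal S}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\quad}

\title{The sharp Lebesgue exponent for uniqueness of weak solutions to the 3-D viscous primitive equations of large-scale moist atmosphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract.}\quad We determine the Lebesgue spaces of initial data in which the three-dimensional viscous primitive equations of large-scale moist atmosphere are globally well-posed. First, we prove that every datum in $L^4$ has exactly one finite-energy weak solution. Second, for every $2\le p<4$ we construct a dense set of data in $L^p$, each of which has a continuum of weak solutions satisfying the energy equality. No external force is needed, and the construction includes the dry atmosphere. Thus weak solutions of Lions--Temam--Wang type are not unique in three dimensions. All of them are nevertheless attracted by the global attractor of the strong solutions.}
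\end{minipage}
\end{center}

\section{Introduction}

The primitive equations describe the large-scale atmosphere under the hydrostatic approximation. Their use in prediction presupposes that the initial state determines the motion. Lions, Temam and Wang \cite{LTW} gave the viscous equations their mathematical formulation and constructed global weak solutions of finite energy, leaving uniqueness open. Weak solutions of the moist model were studied in \cite{GH0}.

For data in $H^1$ the theory is well developed. Cao and Titi \cite{CT} proved global well-posedness for the ocean. Guo and Huang \cite{GH} proved it for the moist atmosphere and constructed a weak attractor. This attractor was later shown to be compact, strongly attracting and finite-dimensional, see \cite{ZG,Z,YL}.

Below $H^1$, the known uniqueness theorems need some regularity in the vertical variable, continuity, or smallness of the rough part of the data. We mention data with a vertical derivative in $L^2$ \cite{BGMR,TM}, continuous data \cite{KPRZ}, small bounded perturbations of such data \cite{LT}, and the results in anisotropic spaces of \cite{GG,BI}. Li and Titi \cite{LT} point out that uniqueness for data merely in $L^p$ is open, and they treat bounded data when the discontinuity is small. Recently Li, Liu, Titi and Wang \cite{LLTW} proved uniqueness for all $L^2$ data in two dimensions. In three dimensions, Boutros, Markfelder and Titi \cite{BMT} obtained non-uniqueness for generalized solutions, in a class larger than the energy class.

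In the present paper we settle the three-dimensional question on the whole Lebesgue scale. Our main results are Theorem 3.2 and Theorem 3.3. Together they say that, for $2\le p\le\infty$,
\[
\mbox{\it all data in $L^p$ have a unique weak solution if and only if $p\ge4$.}
\]
The first theorem extends the well-posedness theorem of \cite{GH} from $H^1$ to $L^4$, and the second shows that the exponent cannot be lowered. The exponent is not the value $3$ suggested by the Navier--Stokes scaling. Indeed, at horizontal scale $r$, a vertical velocity displaces waves of amplitude $A$ and vertical wavelength $r$, and the resulting stress produces a new vertical velocity. The gain of this loop is $A^2r$. For waves filling a column of width $r$, this is the square of their $L^4$-norm.

Several ideas come from earlier work. The $L^4$ estimates belong to the line started in \cite{CT,GH}. Regularity at positive times and the energy equality were proved in \cite{LT} for Leray--Hopf solutions of the velocity equation. We remove the energy inequality from the hypotheses by renormalization, as for advection--diffusion equations with square integrable drift \cite{BCC}. The difference of two solutions is measured in a negative vertical norm in \cite{LLTW}. Non-uniqueness through a cascade from small to large scales was obtained for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP} and, in the energy class, by Hou, Qin, Song and Zhang \cite{HQSZ}. The scheme of correcting a growing linear mode by a smaller remainder is that of \cite{JS,ABC}. The amplification used here is different from those in these papers and is specific to hydrostatic flow.

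There are three key points. First, we estimate the vertical primitive $\psi$ of the difference of two velocities in $L^4$. Second, since $\psi$ and one of the solutions $U$ are carried by the same flow, we can estimate $|U||\nabla\psi|$ in $L^2$. This controls the term that loses a derivative. Third, below $L^4$ we place two waves at each scale of a lacunary sequence. One of them receives a vertical velocity from the previous scale, and the other passes it on to the next. Their supports are disjoint, which prevents a scale from amplifying its own output.

Sections 2 and 3 contain the equations and the results, and section 4 contains the preliminaries. Regularity, uniqueness, non-uniqueness and long-time behavior are treated in sections 5, 6, 7 and 8.

\section{The three-dimensional viscous primitive equations of large-scale moist atmosphere}

Let $\Omega=S^2\times(0,1)$, with points $(x,\xi)$. We study the system of \cite{GH} for the horizontal velocity $v$, the temperature $T$ and the mixing ratio $q$:
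\begin{gather}
v_t+B(v,v)+fv^\perp+\nabla\Phi-L_1v=0,\label{ev}\\
T_t+B(v,T)-g(1+aq)W(v)-L_2T=Q_1,\label{eT}\\
q_t+B(v,q)-L_3q=Q_2,\label{eq}\\
\Phi=\Phi_s(t,x)+\int_\xi^1g(1+aq)T\,d\xi',\qquad \dv\bar v=0.\label{eP}
\end{gather}
Here $\nabla$ and $\dv$ are horizontal, $\bar v=\int_0^1v\,d\xi$, $v^\perp$ is $v$ rotated by a right angle, and
\[
W(v)=\int_\xi^1\dv v\,d\xi',\qquad B(v,X)=\nabla_vX+W(v)X_\xi,\qquad L_i=\nu_i\triangle+\mu_i\partial_\xi^2 .
\]
On vector fields $\triangle$ is the Hodge Laplacian, which commutes with $\dv$. The constants $\nu_i,\mu_i,a$ are positive. The smooth function $f$ is the Coriolis parameter divided by the Rossby number, and $g(\xi)=bP/((P-p_0)\xi+p_0)$ with $b>0$ and $0<p_0<P$. The sources $Q_1,Q_2\in H^1(\Omega)$ are fixed throughout, and may be zero. The boundary and initial conditions are
\begin{gather}
\xi=1:\ v_\xi=0,\ T_\xi=-\alpha_sT,\ q_\xi=-\beta_sq;\qquad \xi=0:\ v_\xi=0,\ T_\xi=q_\xi=0,\label{bc}\\
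U|_{t=0}=U_0,\qquad U=(v,T,q),\label{ic}
\end{gather}
where $\alpha_s,\beta_s>0$. We denote the problem (\ref{ev})--(\ref{ic}) by (IBVP).

We shall use the vertical primitive
\[
\I F=\int_\xi^1(F-\bar F)\,d\xi',
\]
which vanishes at $\xi=0,1$. If $\dv\bar v=0$, then
\begin{equation}\label{cons}
W(v)=\dv\I v,\qquad B(v,X)=\dv(v\otimes X)+(W(v)X)_\xi .
\end{equation}

\section{Statements of main results}

The energy space $H$, the space $V\subset H^1$, and weak and strong solutions are defined in subsection 4.1. No energy inequality is required of a weak solution.

\head{Theorem 3.1} For every $U_0\in H$, (IBVP) has a weak solution. Every weak solution belongs to $C([0,\infty);H)$, satisfies the energy equality (\ref{en}), and is a strong solution on $[t_1,t_2]$ whenever $0<t_1<t_2$.

\head{Theorem 3.2} Let $U_0\in H\cap L^4(\Omega)$. Then (IBVP) has exactly one weak solution $U$, and $U\in C([0,\infty);L^4(\Omega))$. Moreover, if $U^n$ are any weak solutions with $U^n(0)\to U_0$ in $H$, then $U^n\to U$ in $L^2_{loc}([0,\infty);H)$.

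\head{Theorem 3.3} Let $2\le p<4$, and let $U^\flat=(v^\flat,T^\flat,q^\flat)\in H$ be smooth on $\overline\Omega$. There are fields $v^\sharp$, with zero vertical mean and arbitrarily small $L^p$-norm, such that (IBVP) with
\[
U_0=(v^\flat+v^\sharp,T^\flat,q^\flat)
\]
has a family of weak solutions $U^\lambda$, $-1\le\lambda\le1$, no two of which coincide on any interval $(0,t)$. In particular, the data with a continuum of weak solutions are dense in $H\cap L^p(\Omega)$.

\head{Proposition 3.4} Let $\mathcal A\subset V$ be the global attractor of the strong solutions. For every $R>0$, ${\rm dist}_V(U(t),\mathcal A)\to0$ as $t\to\infty$, uniformly over all weak solutions with $|U_0|_2\le R$.

\head{Remark 3.5} If $Q_2=0$ and $q^\flat=0$, then $q\equiv0$, so Theorem 3.3 contains the dry atmosphere. The proofs of Theorems 3.1--3.3 use no special property of the sphere. With $T$ and $q$ omitted, they apply to the velocity equation on $\mathbb T^2\times(0,1)$ with stress-free boundaries, which is the setting of \cite{LT}.

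\head{Remark 3.6} The field $v^\sharp$ depends on $p$. We make no claim about borderline spaces such as weak $L^4$.

\section{Preliminaries}
\subsection{Some function spaces}

We write $|\cdot|_p$ for the norm of $L^p(\Omega)$ and $\nabla_3=(\nabla,\partial_\xi)$. The notation $A\lesssim A'$ means $A\le CA'$, and $c$ is a positive constant that may change from line to line. Let
\[
H=\{(v,T,q)\in L^2(\Omega):\ \dv\bar v=0\},\qquad V=H\cap H^1(\Omega).
\]
The operators $-L_i$ with the conditions (\ref{bc}) are defined by the usual symmetric forms on $H^1$. The sum $\mathfrak a(U,U)$ of these three forms is equivalent to $\|U\|_V^2$.

A {\it weak solution} is a weakly continuous map $U:[0,\infty)\to H$ with $U(0)=U_0$ and $U\in L^2_{loc}([0,\infty);V)$, which satisfies (\ref{ev})--(\ref{eq}) in variational form against smooth test functions. The test field for (\ref{ev}) has a divergence-free vertical mean, so $\Phi_s$ does not appear. A solution is {\it strong} on $[t_1,t_2]$ if it lies in $C([t_1,t_2];V)\cap L^2(t_1,t_2;H^2)$.

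On a time interval $(t_1,t_2)$ of length at most one, put
\begin{gather*}
\|F\|_{r,s}=\big\|\,\|F\|_{L^s_\xi(0,1)}\big\|_{L^r((t_1,t_2)\times S^2)},\\
\E(X)^2=\sup_t|X|_2^2+\|\nabla_3X\|_{2,2}^2,\qquad
\M(X)^4=\sup_t|X|_4^4+\big\||X||\nabla_3X|\big\|_{2,2}^2 .
\end{gather*}
In section 7 we work on $(0,t_0]$, $t_0\le1$, with the weighted norms
\begin{gather*}
[F]_\alpha=\sup_{0<t\le t_0}t^{-\alpha/2}|F(t)|_\infty,\\
\langle F\rangle_\alpha=[F]_\alpha+[\nabla F]_{\alpha-1},\qquad
\nn F_\alpha=\langle F\rangle_\alpha+[F_\xi]_{\alpha-1}.
\end{gather*}
The exponents add under multiplication, and $[F]_\alpha\le t_0^{(\beta-\alpha)/2}[F]_\beta$ for $\alpha<\beta$. We also use the pointwise notation $|F|^*=|F|+t^{1/2}|\nabla F|$.

\subsection{Some lemmas}

\head{Lemma 4.1 (\cite{GH,ZG})} Every $U_0\in V$ has a unique global strong solution $S(t)U_0$. There is a compact invariant set $\mathcal A\subset V$ which attracts the bounded subsets of $V$ under $S(t)$, in the norm of $V$.

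\medskip
The second assertion is used only in section 8.

\head{Lemma 4.2} We have $\|W(v)\|_{2,\infty}\lesssim\|\nabla v\|_{2,2}$ and
\[
\|X\|_{4,2}+\|X\|_{\frac{10}3,\frac{10}3}\lesssim\E(X),\qquad
\|X\|_{8,4}+\|X\|_{\frac{20}3,\frac{20}3}\lesssim\M(X).
\]

\head{Proof.} The bound for $W$ is immediate. By the inequalities of Minkowski and Ladyzhenskaya,
\[
\|X\|_{L^4(S^2;L^2_\xi)}^2\le\int_0^1\|X\|^2_{L^4(S^2)}d\xi\lesssim|X|_2\|X\|_{H^1}.
\]
Also $|X|_{10/3}^{10/3}\lesssim|X|_2^{4/3}\|X\|_{H^1}^2$. Integration in time gives the bounds by $\E(X)$. Applying them to $|X|^2$ gives the bounds by $\M(X)$. \hfill$\Box$

\head{Lemma 4.3} A weak solution satisfies (\ref{ev}) against all smooth test fields, with $\Phi=\mathcal R(v\otimes v,v,T,qT)$. Here $\mathcal R$ is a fixed linear operator, and $\|\mathcal RF\|_{r,\infty}\lesssim\|F\|_{r,1}$ for $1<r<\infty$.

\head{Proof.} Let $\Phi'=\Phi-\Phi_s$. By (\ref{cons}), the divergence of the vertical mean of (\ref{ev}) vanishes if we take
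\[
\Phi_s=-\triangle^{-1}\dv\big(\dv\overline{v\otimes v}+f\bar v^\perp\big)-\overline{\Phi'} .
\]
This is the condition for the equation to hold also against gradients of functions of $x$. The bound is the Calder\'on--Zygmund inequality on $S^2$. \hfill$\Box$

\head{Lemma 4.4} Let $v\in L^2(t_1,t_2;H^1)$ with $\dv\bar v=0$. Let $X\in L^2(t_1,t_2;H^1)$ be weakly continuous in $L^2$ on $[t_1,t_2]$, and suppose that
\[
X_t+B(v,X)-L_iX=\nabla\Psi+F,\qquad\|\Psi\|_{2,2}+\|F\|_{\frac43,2}<\infty,
\]
where $\Psi=0$ if $X$ is a scalar. Let $\beta(X)$ be a smooth function of $|X|^2$ whose Hessian in $X$ is bounded. Then the equation may be tested with $\beta'(X)$ between any two times. The time derivative gives the increment of $\int_\Omega\beta(X)$, and the term $B(v,X)$ gives zero. In particular $X\in C([t_1,t_2];L^2)$.

\head{Proof.} Suppose first that $\beta'$ is bounded. We have $X_t=f_1+f_2$ with $f_1\in L^2((H^1)')$ and $f_2\in L^1(L^1)$. Apply the chain rule to $X_\epsilon=e^{\epsilon L_i}X$. As $\epsilon\to0$, $e^{\epsilon L_i}f_j\to f_j$ in these two spaces. Moreover $\beta'(X_\epsilon)\to\beta'(X)$ in $L^2(H^1)$ and boundedly in measure, and $X_\epsilon(t)\to X(t)$ in $L^2$ for every $t$. Thus we can pass to the limit. The transport term becomes $\int(v,W(v))\cdot\nabla_3\beta(X)$. It vanishes because $\beta(X)\in H^1$, while $(v,W(v))\in L^2$ is solenoidal and tangent to the boundary.

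In general, apply this to the bounded gradient field $\beta'(X)(1+|X|^2/n^2)^{-1/2}$. The transport term has disappeared, and the other terms converge as $n\to\infty$ by dominated convergence and Lemma 4.2. The choice $\beta=|X|^2/2$ shows that $|X(t)|_2$ is continuous. \hfill$\Box$

\medskip
Write $\nu=\nu_1$ and $\mu=\mu_1$. Let $K_t(x,y)$ be the kernel of $e^{\nu t\triangle}$ on vector fields. For bounded times we have the standard estimates (cf.\ \cite[Chapter 2]{BGV})
\begin{equation}\label{gauss}
|\partial_t^i\nabla_x^j\nabla_y^lK_t(x,y)|\lesssim t^{-i-(j+l)/2}\Gamma_t(x,y),\qquad\Gamma_t=t^{-1}e^{-c\,{\rm dist}(x,y)^2/t},
\end{equation}
and the same estimates hold for the scalar kernel. After rescaling about a point, $K_t$ converges to the Euclidean kernel. The composition of $\Gamma_s$ and $\Gamma_t$ is $\lesssim\Gamma_{s+t}$, with a smaller $c$.

Let $\Pi$ be the Helmholtz projection on $S^2$, and put
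\[
\mathcal PF=F-\bar F+\Pi\bar F,\qquad\D F=\int_0^te^{(t-s)L_1}\mathcal PF\,ds,\qquad\Ss Z=W(\D\dv Z).
\]
Let $L_D$ be $L_1$ with Dirichlet conditions in $\xi$. The cosine expansion shows that $\I e^{tL_1}\mathcal P=e^{tL_D}\I$. Hence
\begin{equation}\label{WD}
W(\D F)=\int_0^t\dv e^{(t-s)L_D}\I F\,ds .
\end{equation}

\head{Lemma 4.5} Let $\alpha>-2$ and $0<\eta<1$. With constants independent of $t_0$, we have:

(a) $\nn{\D F}_{\alpha+2-\eta}+[W(\D F)]_{\alpha+1}\lesssim[F]_\alpha$. The Duhamel integrals $\D_2,\D_3$ of $L_2,L_3$ satisfy $\nn{\D_iF}_{\alpha+2}\lesssim[F]_\alpha$.

(b) $\nn{\D\dv Z}_{\alpha+1-\eta}\lesssim\langle Z\rangle_\alpha$ and $[\Ss Z]_\alpha\lesssim\langle\I Z\rangle_\alpha\lesssim\langle Z\rangle_\alpha$.

(c) If $F=0$ at $\xi=0,1$, then $\nn{\D F_\xi}_{\alpha+1}+[W(\D F_\xi)]_{\alpha+1}\lesssim[F]_\alpha+[F_\xi]_{\alpha-1}$.

\head{Proof.} In $L^\infty$, each derivative on the heat semigroup costs $(t-s)^{-1/2}$. The projection is bounded on $L^{2/\eta}(S^2)$, so it costs $(t-s)^{-\eta/2}$. It does not occur in (\ref{WD}), nor in (c), where the vertical mean is zero. This proves (a). In (b) and (c), split the integral at $t/2$. For $s>t/2$ leave the derivative on $Z$ or $F$. For $s<t/2$ move it to the kernel, and use the integrability of $s^{\alpha/2}$. In (c) one uses $e^{tL_1}F_\xi=\partial_\xi e^{tL_D}F$ and $\I F_\xi=-F$. \hfill$\Box$

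\section{Regularity of weak solutions}
\subsection{Proof of Theorem 3.1}

\head{The energy equality.} By Lemmas 4.2 and 4.3, a weak solution has $\|\Phi\|_{2,\infty}<\infty$, and
\[
\|(1+aq)W(v)\|_{\frac43,2}\lesssim\|1+|q|\|_{4,2}\|W(v)\|_{2,\infty}<\infty .
\]
So Lemma 4.4 applies to $v$, $T$ and $q$. Since $-\int_\Omega\Phi\dv v=\int_\Omega g(1+aq)TW(v)$, the coupling terms cancel. We obtain $U\in C([0,\infty);H)$ and
\begin{equation}\label{en}
\frac12|U(t)|_2^2+\int_0^t\mathfrak a(U,U)=\frac12|U_0|_2^2+\int_0^t\!\!\int_\Omega(Q_1T+Q_2q).
\end{equation}

\head{Compactness and existence.} Let $U^n$ be weak solutions whose data converge in $H$. By (\ref{en}) they are bounded in $L^\infty(H)\cap L^2(V)$ on bounded intervals. By (\ref{cons}) their time derivatives are bounded in $L^2(H^{-m})$ for large $m$. By the Aubin--Lions lemma, a subsequence converges strongly in $L^2(H)$, weakly in $L^2(V)$, and weakly in $H$ at every time. Each nonlinear term in (\ref{cons}) is a product of a strongly and a weakly convergent factor in $L^2$, so the limit is a weak solution. Approximating $U_0$ by elements of $V$ and using Lemma 4.1, we get existence.

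\head{Estimates about the difference of two solutions.} Let $U_1$ be a weak solution, and let $U_2$ be strong on $[t_1,t_2]$. The difference $\hat U=(u,\hat T,\hat q)=U_1-U_2$ satisfies
\begin{align*}
u_t+B(v_1,u)-L_1u&=-B(u,v_2)-\nabla\hat\Phi-fu^\perp,\\
\hat T_t+B(v_1,\hat T)-L_2\hat T&=-B(u,T_2)+g\big((1+aq_1)W(u)+a\hat qW(v_2)\big),\\
\hat q_t+B(v_1,\hat q)-L_3\hat q&=-B(u,q_2).
\end{align*}
Put $E=\E(\hat U)$. By Lemma 4.2,
\begin{equation}\label{Bs}
\|B(u,U_2)\|_{\frac43,2}\lesssim\big(\|\nabla U_2\|_{2,\infty}+\|\partial_\xi U_2\|_{4,2}\big)E,
\end{equation}
and both norms of $U_2$ are finite. By Lemma 4.3, $\|\hat\Phi\|_{2,\infty}\lesssim\|1+|U_1|+|U_2|\|_{4,2}E$. Lemma 4.4 and H\"older's inequality give
\begin{equation}\label{diff}
\begin{split}
E^2\lesssim{}&|\hat U(t_1)|_2^2+\big(\|1+|U_1|+|U_2|\|_{4,2}+\|\nabla v_2\|_{2,2}\big)E^2\\
&+\sup_t\Big|\int_{t_1}^t\!\int_\Omega B(u,U_2)\cdot\hat U\Big|.
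\end{split}
\end{equation}
All the norms of $U_1,U_2$ in (\ref{Bs}) and (\ref{diff}) are small on short intervals. So $\hat U(t_1)=0$ implies $\hat U=0$, first on a short interval and then, step by step, on $[t_1,t_2]$.

A weak solution has $U(t_1)\in V$ for almost every $t_1$. For such $t_1$ we conclude that
\begin{equation}\label{ws}
U(t)=S(t-t_1)U(t_1),\qquad t\ge t_1 .
\end{equation}
This proves Theorem 3.1. \hfill$\Box$

\subsection{$L^4$ estimates about weak solutions}

\head{Proposition 5.1} Let $U$ be any weak solution with $U_0\in L^4$. Then $\M(v)$, $\M(T)$ and $\M(q)$ are finite on some interval $(0,t_2)$, and $U\in C([0,\infty);L^4)$.

\head{Proof.} For $N\ge1$ and $X\in\{v,T,q\}$, let $\rho_X=|X|(1+|X|^2/N^2)^{-1/2}$. Define $\beta_N$ by $\beta_N'(X)=\rho_X^2X$ and $\beta_N(0)=0$. Then $\beta_N(X)$ is comparable to $\rho_X^2|X|^2$ and increases to $|X|^4/4$ as $N\to\infty$. Put
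\[
\rho=\sum_X\rho_X,\qquad\Theta=\sum_X\rho_X|X|,\qquad
E_N^2=\sum_X\Big(\sup_t|\rho_XX|_2^2+\|\rho_X\nabla_3X\|_{2,2}^2\Big).
\]
The number $E_N$ is finite. The function $\rho$ is comparable to $\min(|U|,N)$, and $\Theta$ is comparable to $\rho|U|$. Lemma 4.2 gives
\[
\|\rho\|_{8,4}^2\lesssim\|\Theta\|_{4,2}\lesssim E_N .
\]
Let $\epsilon=\|1+|U|\|_{4,2}+\|\nabla v\|_{2,2}+t_2$, which tends to zero with $t_2$.

We split the argument of $\mathcal R$ into its parts on $\{|U|\le N\}$ and on $\{|U|>N\}$. These are bounded by constant multiples of $(1+|U|)\rho$ and $(1+|U|)\Theta/N$ respectively. Accordingly $\Phi=\Phi^{(1)}+\Phi^{(2)}$, where
\[
\|\Phi^{(1)}\|_{\frac83,\infty}\lesssim\epsilon\|\rho\|_{8,4},\qquad\|\Phi^{(2)}\|_{2,\infty}\lesssim\epsilon N^{-1}\|\Theta\|_{4,2}.
\]
Since $\rho\le3N$, it follows that $\|\Phi\rho\|_{2,2}\lesssim\epsilon E_N$.

Now test the equation of $X$ with $\rho_X^2X$, as Lemma 4.4 permits. Diffusion gives at least $c\rho_X^2|\nabla_3X|^2$, and the Coriolis term vanishes. The other terms are bounded by
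\[
\|\Phi\rho\|_{2,2}E_N+\iint\Big(|W(v)|(1+\Theta)\Theta+(|Q_1|+|Q_2|)\Theta^{3/2}\Big)\lesssim\epsilon(1+E_N^2),
\]
where we used $Q_i\in L^4$. Thus, for $t\le t_2$,
\begin{equation}\label{L4}
\int_\Omega\beta_N(X(t))+c\int_0^t\!\!\int_\Omega\rho_X^2|\nabla_3X|^2\le\frac14|X(0)|_4^4+C\epsilon(1+E_N^2).
\end{equation}
For small $t_2$, summing over $X$ bounds $E_N$ independently of $N$. Letting $N\to\infty$ we get $\M(X)<\infty$. Then (\ref{L4}) gives $\limsup_{t\to0}|X(t)|_4\le|X(0)|_4$. Together with weak convergence, this proves continuity in $L^4$ at $t=0$. Continuity for $t>0$ follows from Theorem 3.1. \hfill$\Box$

\section{The uniqueness of weak solutions}

\noindent{\bf Proof of Theorem 3.2.}\quad Let $U_1,U_2$ be weak solutions with the same datum in $L^4$. We keep the notation of subsection 5.1 and work on $(t_1,t_2)$, where $0<t_1<t_2$. Both solutions are strong there. By Lemma 4.2 and the equations, their time derivatives are in $L^2(L^2)$. Since also $U_i\in L^\infty(L^6)$, the computations below are legitimate.

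Let $\epsilon$ be the sum of the following norms, taken over $(0,t_2)$, for $i=1,2$ and $X\in\{v_2,T_2,q_2\}$:
\[
\|1+|U_i|\|_{8,4},\quad\|U_i\|_{\frac{20}3,\frac{20}3},\quad\|\nabla U_i\|_{2,2},\quad\big\||X||\nabla_3X|\big\|_{2,2},\quad\|Q_i\|_{2,2}.
\]
By Proposition 5.1, $\epsilon\to0$ as $t_2\to0$. We assume $\epsilon\le1$. Constants may depend on $\sup_t|U_2|_4$, but not on $t_1$ or $t_2$.

\head{The equation for the vertical primitive.} Let $\psi=\I u$. Then $\psi=0$ at $\xi=0,1$, $W(u)=\dv\psi$, and $u=\bar u-\psi_\xi$. Apply $\I$ to the difference of the momentum equations, written in the form (\ref{cons}). This removes the surface geopotential. The vertical flux produces
\[
W(v_1)v_1-W(v_2)v_2=(\dv\psi)v_1-W(v_2)\psi_\xi+W(v_2)\bar u,
\]
and $W(v_2)\bar u=\dv(\I v_2\otimes\bar u)-\nabla_{\I v_2}\bar u$. Hence
\begin{equation}\label{psi}
\psi_t+B(v_2,\psi)-L_1\psi+f\psi^\perp=\dv G+F_1+F_2,
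\end{equation}
where
\begin{gather*}
G=\I v_2\otimes\bar u-\I(v_1\otimes v_1-v_2\otimes v_2)-(\I\hat\Phi)\,{\rm Id},\\
F_1=-\nabla_{\I v_2}\bar u,\qquad F_2=(\dv\psi)v_1+\nabla_{v_2}\psi .
\end{gather*}
We have $|G|\lesssim\int_0^1(1+|U_1|+|U_2|)|\hat U|\,d\xi$. So H\"older's inequality and Lemma 4.2 give
\begin{equation}\label{GF}
\|G\|_{\frac83,\infty}+\|F_1\|_{\frac85,\infty}\lesssim\epsilon E .
\end{equation}

\head{$L^4$ estimates about $\psi$.} Put $M=\M(\psi)$ and test (\ref{psi}) with $|\psi|^2\psi$. A product of three functions in $L^{20/3}$ is in $L^2$. Therefore
\begin{align*}
M^4&\lesssim|\psi(t_1)|_4^4+\|G\|_{\frac83,\infty}\|\psi\|_{8,4}M^2+\|F_1\|_{\frac85,\infty}\|\psi\|_{8,4}^3\\
&\qquad+M^2\big\|(|v_1|+|v_2|)|\psi|^2\big\|_{2,2}\\
&\lesssim|\psi(t_1)|_4^4+\epsilon EM^3+\epsilon M^4 .
\end{align*}
For small $\epsilon$ we obtain
\begin{equation}\label{Mest}
M\lesssim|\psi(t_1)|_4+\epsilon E .
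\end{equation}

\head{$L^2$ estimates about $|U_2||\nabla\psi|$.} Let
\[
D^2=\iint\big(|U_2|^2|\nabla_3\psi|^2+|\psi|^2|\nabla_3U_2|^2\big).
\]
For $X\in\{v_2,T_2,q_2\}$, test (\ref{psi}) with $|X|^2\psi$, test the equation of $X$ with $|\psi|^2X$, and add. The transport terms cancel, because both equations contain $B(v_2,\cdot)$. The Coriolis terms vanish, and so do the boundary terms. After summation over $X$, diffusion gives at least $cD^2$, apart from cross terms bounded by
\[
\iint|\psi||\nabla_3\psi||X||\nabla_3X|\le\epsilon M^2 .
\]
The remaining terms are estimated as follows, using (\ref{GF}) and $\|\Phi_2\|_{\frac83,\infty}\lesssim\epsilon$, where $\Phi_2$ is the geopotential of $U_2$:
\begin{align*}
\dv G:&\quad\|G\|_{\frac83,\infty}\|U_2\|_{8,4}D\lesssim\epsilon ED,\\
F_1:&\quad\|F_1\|_{\frac85,\infty}\|U_2\|_{8,4}^2\|\psi\|_{8,4}\lesssim\epsilon EM,\\
F_2:&\quad\big\|(|v_1|+|v_2|)|U_2||\psi|\big\|_{2,2}D\lesssim MD,\\
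\nabla\Phi_2:&\quad\|\Phi_2\|_{\frac83,\infty}\|\psi\|_{8,4}D\lesssim MD,\\
g(1+aq_2)W(v_2):&\quad\|W(v_2)\|_{2,\infty}\|1+|U_2|\|_{8,4}^2\|\psi\|_{8,4}^2\lesssim M^2,\\
Q_i:&\quad\|Q_i\|_{2,2}\big\||U_2||\psi|^2\big\|_{2,2}\lesssim M^2 .
\end{align*}
The initial term is at most $|\psi(t_1)|_4^2|U_2(t_1)|_4^2\lesssim M^2$. Young's inequality and (\ref{Mest}) give
\begin{equation}\label{Dest}
D\lesssim M+\epsilon E\lesssim|\psi(t_1)|_4+\epsilon E .
\end{equation}

\head{$L^2$ estimates about $\hat U$.} We have $\int_\Omega B(u,U_2)\cdot\hat U=-\int_\Omega B(u,\hat U)\cdot U_2$. So the last term of (\ref{diff}) is bounded by
\[
\Big(\|u\|_{\frac{10}3,\frac{10}3}\|U_2\|_{5,5}+\|(\dv\psi)U_2\|_{2,2}\Big)E\lesssim(\epsilon E+D)E .
\]
Fix $t_2$ so that $\epsilon$ is small. From (\ref{diff}) and (\ref{Dest}) we get
\[
E\lesssim|\hat U(t_1)|_2+|\psi(t_1)|_4\lesssim|\hat U(t_1)|_4 .
\]
By Proposition 5.1 the right side tends to zero as $t_1\to0$. Hence $U_1=U_2$ on $[0,t_2]$, and by (\ref{ws}) for all time. The assertion about $U^n$ follows from uniqueness and the compactness in subsection 5.1. \hfill$\Box$

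\section{The non-uniqueness of weak solutions}
\subsection{The initial datum and the growing mode}

Given $2\le p<4$, fix $0<\delta\le1/100$ with $2\delta<2/p-1/2$. Let $\eta=3\delta$, and fix an integer $J\ge1/\delta$. Starting from a small $r_1>0$, define
\begin{gather*}
\varepsilon_k=r_k^\delta,\qquad r_{k+1}=\varepsilon_kr_k,\qquad\tau_k=r_{k+1}^2,\qquad A_k=r_k^{-1/2}\varepsilon_k^{-5/3},\\
m_k=\pi\lceil1/(\pi r_k)\rceil,\qquad n_k=m_k+2\pi .
\end{gather*}
Constants in this section are independent of $k$ and $t_0$. For $s>0$ we have $\sum_kr_k^s<\infty$ and $\sum_kr_k^{-s}e^{-ct/r_k^2}\lesssim t^{-s/2}$.

Fix $x_0\in S^2$ and a unit tangent vector $e$ at $x_0$. We use normal coordinates at $x_0$ with first axis $e$, and we identify tangent vectors by radial parallel transport. We write $d(x)={\rm dist}(x,x_0)$ and $X\odot X'=X\otimes X'+X'\otimes X$.

Fix a nonzero $\zeta_*\ge0$ in $C_c^\infty(\{1<|y|<2\})$. The {\it emitter} and the {\it receiver} of level $k$ are
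\[
\zeta_k=e^{\nu t\triangle}\big(\zeta_*(x/r_k)e\big),\qquad
\varphi_k=e^{\nu t\triangle}(-\tau_k\triangle)^J\big(\varphi_*(x/r_{k+1})e_k\big).
\]
The function $\varphi_*\in C_c^\infty(\mathbb R^2)$ and the bounded sequence of vectors $e_k$ will be chosen in Lemma 7.2. Put
\begin{equation}\label{vb}
v^b=\sum_kA_k\big(e^{-\mu m_k^2t}\varphi_k\cos m_k\xi+e^{-\mu n_k^2t}\zeta_k\cos n_k\xi\big),\qquad v^\sharp=v^b|_{t=0}.
\end{equation}
Then $v^b=e^{tL_1}v^\sharp$, the vertical mean of $v^\sharp$ is zero, and
\begin{equation}\label{Lp}
|v^\sharp|_p\lesssim\sum_kA_kr_k^{2/p}\le\sum_kr_k^{\delta/3}.
\end{equation}
The constant here will not depend on $r_1$, so $|v^\sharp|_p\to0$ as $r_1\to0$.

\head{Pointwise estimates about the waves.} By (\ref{gauss}), for $t\le1$,
\begin{align}
|\varphi_k|^*&\lesssim\tau_k\Big(\frac{\tau_k}{t+\tau_k}\Big)^J\Gamma_{t+\tau_k}(x,x_0),\label{phi}\\
|\zeta_k|^*&\lesssim\tilde\zeta_k:=\int_{r_k<d(y)<2r_k}\Gamma_t(x,y)\,dy\lesssim1 .\label{zeta}
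\end{align}
For (\ref{phi}) with $t\ge\tau_k$, we move $\triangle^J$ to the kernel. Every $x$ is at distance at least $r_k/2$ either from $x_0$ or from the annulus in (\ref{zeta}). Thus, for $0\le s\le1$,
\begin{equation}\label{sep}
\Gamma_{t+s}(x,x_0)\tilde\zeta_k\lesssim(t+s)^{-1}e^{-cr_k^2/(t+s)}\lesssim r_k^{-2}.
\end{equation}
Combining (\ref{phi}) with the first inequality in (\ref{sep}), we get
\begin{equation}\label{tiny}
|\varphi_k|^*\tilde\zeta_k\lesssim\varepsilon_k^{2J+2}\le r_k^2 .
\end{equation}
We also have $|\nabla\varphi_k|+|\nabla\zeta_k|\lesssim1/r_{k+1}$ and $A_k/\varepsilon_k\le r_k^{-1/2-\eta}$. Summation gives
\begin{equation}\label{bg}
\nn{v^b}_{-\frac12-\eta}+[W(v^b)]_{-\frac12-\eta}\lesssim1 .
\end{equation}

\head{Lemma 7.1} There are $\varkappa>0$ and a periodic sequence of nonzero smooth real functions $\chi_k$ on $[0,1]$, vanishing at $0$ and $1$, such that
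\[
\varkappa\,\I(\chi_{k+1}\sin2\pi\xi)=\chi_k .
\]

\head{Proof.} Let $j_0$ be a positive zero of the Bessel function $J_0$, and put $\varkappa=2\pi j_0$. The function
\[
\chi(\xi)=e^{ij_0\cos2\pi\xi}\int_0^\xi e^{-ij_0\cos2\pi s}ds
\]
vanishes at $0$ and $1$ and satisfies $1-\chi'=i\varkappa\chi\sin2\pi\xi$. Applying $\I$, we find $\chi=i\varkappa\,\I(\chi\sin2\pi\xi)$. Take $\chi_k={\rm Re}(i^k\chi)$. Since $\chi_0'(0)=1$, the recursion and periodicity show that no $\chi_k$ vanishes identically. \hfill$\Box$

\head{The growing mode.} For $0<t\le1$ define
\begin{gather*}
h_k=r_k^{4/3}e^{-\mu(m_k^2+n_k^2)t}\,\big(K_t(\cdot,x_0)e\big)\odot\zeta_k,\qquad
z_k=\int_0^te^{\nu(t-s)\triangle}\dv h_k\,ds,\\
w_k=\dv z_k,\qquad v^*=-\sum_k\chi_k'z_k,\qquad w^*=W(v^*)=\sum_k\chi_kw_k .
\end{gather*}
These do not depend on the receivers. By (\ref{sep}), $|h_k|^*\lesssim r_k^{-2/3}e^{-ct/r_k^2}$. Splitting the time integral as in Lemma 4.5, we get
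\begin{equation}\label{wk}
\langle z_k\rangle_{\alpha+1}+[w_k]_\alpha\lesssim r_k^{-2/3-\alpha},\qquad-2<\alpha\le0 .
\end{equation}
Use $\alpha=0$ when $r_k^2\ge t$, and $\alpha=-3/2$ otherwise. This yields
\begin{equation}\label{wstar}
\nn{v^*}_{\frac13}+[w^*]_{-\frac23}+[w^*_\xi]_{-\frac23}\lesssim1 .
\end{equation}

\head{Lemma 7.2} One can choose $\varphi_*$ and, for all small $r_1$, uniformly bounded vectors $e_k$, such that
\begin{equation}\label{mass}
M_k:=\int_0^1\!\!\int_{S^2}w_{k+1}\varphi_k\,dy\,ds\qquad\mbox{satisfies}\qquad\tfrac12m_kA_k^2M_k=\varkappa r_k^{4/3}e .
\end{equation}
Moreover,
\begin{equation}\label{low}
\limsup_{t\to0}t^{1/3}|w^*(t)|_\infty>0 .
\end{equation}

\head{Proof.} Use the variables $s=t/r_k^2$ and $y=x/r_k$, and let $r_k\to0$. The tensors $r_k^{2/3}h_k$ are bounded. For $s>0$ they converge to $h_\infty\,e\otimes e$, where
\[
h_\infty=2e^{-2\mu s}(4\pi\nu s)^{-1}e^{-|y|^2/4\nu s}\,e^{\nu s\triangle}\zeta_*
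\]
is positive and integrable on $(0,\infty)\times\mathbb R^2$. The functions $r_k^{2/3}w_k$ are bounded by (\ref{wk}). Any weak-$*$ limit is a bounded distributional solution of
\[
\partial_sw_\infty-\nu\triangle w_\infty=\partial_1^2h_\infty,\qquad w_\infty(0)=0,
\]
and such a solution is unique. So $r_k^{2/3}w_k\to w_\infty$ weakly-$*$.

In the variables of level $k+1$, and for fixed $e_k$, the receiver $\varphi_k$ converges to $e^{\nu s\triangle}(-\triangle)^J\varphi_*\,e_k$. By (\ref{phi}) the convergence holds in $L^1(ds\,dy)$. Hence the linear map $e_k\mapsto r_{k+1}^{-10/3}M_k$ converges to $c_*{\rm Id}$, where
\[
c_*=\int_0^\infty\!\!\int_{\mathbb R^2}w_\infty\,e^{\nu s\triangle}(-\triangle)^J\varphi_*
=\frac1{2\nu}\int_{\mathbb R^2}\tilde h\;\partial_1^2(-\triangle)^{J-1}\varphi_*,
\]
and $\tilde h=\int_0^\infty e^{\nu s\triangle}h_\infty(s)\,ds$. The second equality follows from Duhamel's formula and Fubini's theorem. The function $\tilde h$ is nonzero and integrable, so its Fourier transform shows that $\partial_1^2\triangle^{J-1}\tilde h\ne0$. Choose $\varphi_*$ with $c_*\ne0$. Condition (\ref{mass}) reads $r_{k+1}^{-10/3}M_k=2\varkappa e/(m_kr_k)$. It therefore has uniformly bounded solutions $e_k$ when $r_1$ is small.

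Since $c_*\neq0$, we have $w_\infty\ne0$. So there are $0<s_1<s_2$ such that, for large $k$, the supremum of $|w_k|_\infty$ over $s_1r_k^2\le t\le s_2r_k^2$ is at least $cr_k^{-2/3}$. On this interval the other levels contribute $o(r_k^{-2/3})$, by (\ref{wk}) with $\alpha=0$ and $\alpha=-3/2$. This proves (\ref{low}). \hfill$\Box$

\subsection{A priori estimates about the linearized problem}

For a scalar $w$ vanishing at $\xi=0,1$, put
\[
Y(w)=-\D\big((wv^b)_\xi\big),\qquad\K w=-\Ss\big(Y(w)\odot v^b\big).
\]
Thus $Y(w)$ is the change in the waves caused by the vertical velocity $w$, and $\K w$ is the vertical velocity caused by the resulting stress. Let
\[
\alpha_0=-\frac23+\frac\delta4,\qquad\alpha_1=\alpha_0+\frac{\delta^2}8 .
\]
Note that $\alpha_1<-\frac35-\eta$.

\head{Proposition 7.3} We have
\begin{gather}
[\Ss(v^b\otimes v^b)]_{\alpha_1}\lesssim1,\label{K1}\\
[\K w]_{\alpha_1}\lesssim[w]_{\alpha_0}+[w_\xi]_{-\frac{11}{10}},\label{K2}\\
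[\K w^*-w^*]_{\alpha_1}\lesssim1 .\label{K3}
\end{gather}

\head{Proof.} Write (\ref{vb}) as $v^b=\sum_jb_j(t,x)\cos\omega_j\xi$. Call $i\ne j$ {\it partners} if they belong to the same level. If $i,j$ are not partners, each of $|\omega_i\pm\omega_j|$ is either zero or at least $c\max(\omega_i,\omega_j)$. If $j$ has level $k$, put $\sigma_j=A_ke^{-ct/r_k^2}$. Then
\[
|b_j|^*\lesssim\sigma_j,\qquad\sum_j\sigma_j\lesssim t^{-1/4-\eta/2},\qquad\sum_j\sigma_j\omega_j^{-1/2}\lesssim t^{-\eta/2}.
\]

\head{Estimates about $v^b\otimes v^b$.} Since $\I$ annihilates constants, for non-partners we have $|\I(\cos\omega_i\xi\cos\omega_j\xi)|\lesssim(\omega_i\omega_j)^{-1/2}$. By (\ref{tiny}), partners contribute at most $\sum_kA_k^2r_k^2\lesssim1$. Thus $\langle\I(v^b\otimes v^b)\rangle_{-2\eta}\lesssim1$, and Lemma 4.5(b) gives (\ref{K1}).

\head{Removal of the non-resonant terms.} Assume $[w_\xi]_{-11/10}\le1$. Then also $|w|\le t^{-11/20}$. Extend $w$ to an odd $2$-periodic Lipschitz function of $\xi$. Let $\gamma_s$ be the kernel of $e^{\mu s\partial_\xi^2}$ on the line. Since $\int|\gamma_s'(y)||y|\,dy=1$,
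\[
\big|\partial_\xi\gamma_s*(w\cos\omega\xi)+\omega e^{-\mu\omega^2s}w\sin\omega\xi\big|\le\sup_\xi|w_\xi| .
\]
Consequently
\[
Y(w)=\sum_j\omega_j\tilde y_j\sin\omega_j\xi+Y',\qquad
\tilde y_j=\int_0^te^{-\mu\omega_j^2(t-s)}e^{\nu(t-s)\triangle}(wb_j)\,ds,
\]
where $\xi$ is a parameter in the last integral. By (\ref{gauss}),
\[
|Y'|^*\lesssim t^{1/5-\eta/2},\qquad|\tilde y_j|^*+|\partial_\xi\tilde y_j|^*\lesssim t^{9/20}\sigma_j .
\]
In particular $\langle Y'\odot v^b\rangle_{-1/10-2\eta}\lesssim1$. The rest of $Y(w)\odot v^b$ is
\[
\frac12\sum_{i,j}\omega_j\big(\sin(\omega_j+\omega_i)\xi+\sin(\omega_j-\omega_i)\xi\big)\,\tilde y_j\odot b_i .
\]
Except for the difference frequency of partners, each sine is either identically zero or has frequency at least $c\omega_j$. After applying $\I$, one integration by parts in $\xi$ cancels the factor $\omega_j$. These terms therefore contribute at most $t^{9/20}(\sum_j\sigma_j)^2\lesssim t^{-1/20-\eta}$ to $|\I(Y(w)\odot v^b)|^*$.

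If $j$ is the emitter of level $k$, then $|\tilde y_j|^*\lesssim t^{9/20}\sigma_j\tilde\zeta_k$. By (\ref{tiny}), the terms in which $i$ is its partner contribute at most
\[
t^{9/20}\sum_kr_kA_k^2e^{-ct/r_k^2}\lesssim t^{9/20-\eta}.
\]
There remain the terms in which $j$ is a receiver and $i$ is its partner. For these, $\omega_j-\omega_i=-2\pi$. Lemma 4.5(b) and homogeneity now give
\begin{equation}\label{red}
\Big[\K w-\sum_k\Ss\big(Z_k(w)\sin2\pi\xi\big)\Big]_{\alpha_1}\lesssim[w_\xi]_{-\frac{11}{10}},
\end{equation}
where
\[
Z_k(w)=\tfrac12m_kA_k^2e^{-\mu(m_k^2+n_k^2)t}\,y_k(w)\odot\zeta_k,\qquad y_k(w)=\int_0^te^{\nu(t-s)\triangle}(w\varphi_k)\,ds .
\]

\head{Estimates about one level.} Let $-2<\alpha\le0$. We have
\[
\int_0^t\Big(1+\frac{t^{1/2}}{(t-s)^{1/2}}\Big)s^{\alpha/2}\Big(\frac{\tau_k}{s+\tau_k}\Big)^Jds\lesssim\tau_k^{1+\alpha/2},
\]
as one sees by splitting at $t/2$. So (\ref{gauss}) and (\ref{phi}) give
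\begin{equation}\label{yk}
|y_k(w)|^*\lesssim[w]_\alpha\,r_{k+1}^{4+\alpha}\,\Gamma_{t+\tau_k}(x,x_0).
\end{equation}
By (\ref{sep}) and the choice of $A_k$,
\begin{equation}\label{Zk}
|Z_k(w)|^*\lesssim[w]_\alpha\,\varepsilon_k^{\alpha+2/3}r_k^\alpha\,e^{-ct/r_k^2}.
\end{equation}
Taking $\alpha=\alpha_0$, we find
\[
\langle Z_k(w)\rangle_{\alpha_1}\lesssim[w]_{\alpha_0}\,\varepsilon_k^{\delta/4}r_k^{-\delta^2/8}=[w]_{\alpha_0}\,r_k^{\delta^2/8}.
\]
This is summable, so (\ref{K2}) follows from (\ref{red}) and Lemma 4.5(b).

\head{Estimates about the growing mode.} We claim that
\begin{equation}\label{claim}
|Z_k(w^*)-\varkappa\chi_{k+1}h_k|^*\lesssim\varepsilon_k^{1/2}r_k^{-2/3}e^{-ct/r_k^2}.
\end{equation}
Consider the contribution of $\chi_lw_l$ to $Z_k(w^*)$. For $l\le k$, use (\ref{wk}) and (\ref{Zk}) with $\alpha=0$. For $l\ge k+2$, use them with $\alpha=-3/2$. The two sums are bounded by $r_k^{-2/3}e^{-ct/r_k^2}$ times $\varepsilon_k^{2/3}$ and $\varepsilon_{k+1}^{5/6}$ respectively. So only $l=k+1$ remains. In view of (\ref{mass}), it is enough to prove
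\begin{equation}\label{mono}
\big|y_k(w_{k+1})-K_t(\cdot,x_0)M_k\big|^*\,\tilde\zeta_k\lesssim\varepsilon_k^{1/2}r_{k+1}^{10/3}r_k^{-2}.
\end{equation}

If $t\le\varepsilon_k^{1/3}r_k^2$, we estimate the two terms separately. By (\ref{yk}) with $\alpha=0$ and the first inequality in (\ref{sep}), each contributes at most $r_{k+1}^{10/3}r_k^{-2}\exp(-c\varepsilon_k^{-1/3})$.

Let $t\ge\varepsilon_k^{1/3}r_k^2$, and put $F=w_{k+1}\varphi_k$. For $s\le t/2$, (\ref{gauss}) gives
\[
|K_{t-s}(x,y)-K_t(x,x_0)|^*\lesssim t^{-3/2}\big(d(y)+s^{1/2}\big).
\]
By (\ref{phi}) and $|w_{k+1}|\lesssim r_{k+1}^{-2/3}$, we have $\iint|F|(d(y)+s^{1/2})\,dy\,ds\lesssim r_{k+1}^{13/3}$. The times $s>t/2$ contribute at most $r_{k+1}^{-2/3}\tau_k(\tau_k/t)^J$ to each of $|y_k(w_{k+1})|^*$ and $|K_tM_k|^*$. Hence
\[
\big|y_k(w_{k+1})-K_t(\cdot,x_0)M_k\big|^*\lesssim r_{k+1}^{13/3}t^{-3/2}\le\varepsilon_k^{1/2}r_{k+1}^{10/3}r_k^{-2}.
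\]
This proves (\ref{mono}) and (\ref{claim}).

The errors in (\ref{claim}) have norms $\langle\cdot\rangle_{\alpha_1}\lesssim r_k^{\delta/4-\delta^2/8}$, which are summable. Finally, by (\ref{WD}) and Lemma 7.1,
\[
\Ss\big(\varkappa\chi_{k+1}h_k\sin2\pi\xi\big)=\int_0^t\dv e^{(t-s)L_D}(\chi_k\dv h_k)\,ds .
\]
The vertical Dirichlet heat flow changes $\chi_k$ by $O((t-s)^{1/2})$ in time $t-s$, and $\sum_k|h_k|^*\lesssim t^{-1/3}$. Splitting at $t/2$ again, we see that the sum over $k$ of the last display is $w^*+O(t^{1/6})$. Together with (\ref{wstar}) and (\ref{red}), this proves (\ref{K3}). \hfill$\Box$

\subsection{The existence of a continuum of solutions}

\noindent{\bf Proof of Theorem 3.3.}\quad Fix $r_1$ so small that Lemma 7.2 applies and $|v^\sharp|_p$ is as small as desired. Let $|\lambda|\le1$. We look for a velocity of the form
\[
v=v^b+u,\qquad u=v'+Y(w)+v'',\qquad w=W(v'),
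\]
where $(v',v'',T,q)$ is a fixed point of the map
\begin{align*}
v'_+&=e^{tL_1}v^\flat-\D\big(\dv(v\otimes v)+F_0\big),\\
v''_+&=-\D\big((W(v)v-wv^b)_\xi\big),\\
T_+&=e^{tL_2}T^\flat+\D_2\big(-B(v,T)+g(1+aq)W(v)+Q_1\big),\\
q_+&=e^{tL_3}q^\flat+\D_3\big(-B(v,q)+Q_2\big).
\end{align*}
Here $F_0=fv^\perp+\nabla\int_\xi^1g(1+aq)T\,d\xi'$. At a fixed point, adding $v^b$, $v'$, $Y(w)$ and $v''$ gives Duhamel's formula for (\ref{ev}) with datum $v^\flat+v^\sharp$.

We consider continuous maps from $(0,t_0]$ to $C^1(\overline\Omega)$ with $\dv\overline{v'}=\dv\overline{v''}=0$, and use the norm
\begin{equation}\label{norm}
\nn{(v',v'',T,q)}_{-\frac1{10}}+[W(v')]_{\alpha_0}+[W(v'')]_{-\frac1{10}} .
\end{equation}
Let $\mathcal X_\lambda$ be the set of such maps at distance at most one from $(\lambda v^*,0,0,0)$. It is a complete metric space.

\head{Estimates about $v$.} On $\mathcal X_\lambda$, by (\ref{wstar}) and $w_\xi=-\dv v'$, we have $[w]_{-2/3}+[w_\xi]_{-11/10}\lesssim1$. By (\ref{bg}) and Lemma 4.5(c), $\nn{Y(w)}_{-1/6-\eta}+[W(Y(w))]_{-1/6-\eta}\lesssim1$. Therefore
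\begin{equation}\label{vest}
\nn u_{-\frac16-\eta}+\nn v_{-\frac12-\eta}+[W(v)-w]_{-\frac12-\eta}+[W(v)]_{-\frac23}\lesssim1 .
\end{equation}
The $\xi$-derivatives of $W(v)$ and of $W(v)-w$ are bounded in $[\cdot]_{-3/2-\eta}$, since they are horizontal divergences of $-v$ and $v'-v$.

\head{Estimates about $v''_+$.} The flux $F=W(v)v-wv^b=(W(v)-w)v^b+W(v)u$ vanishes at $\xi=0,1$. By (\ref{vest}), $[F]_{-1-2\eta}+[F_\xi]_{-2-2\eta}\lesssim1$. Lemma 4.5(c) gives
\[
\nn{v''_+}_{-2\eta}+[W(v''_+)]_{-2\eta}\lesssim1 .
\]

\head{Estimates about $T_+$ and $q_+$.} The worst source terms are $W(v)T_\xi$ and $W(v)q_\xi$, with exponent $-\frac23-\frac{11}{10}>-2$. Since $Q_i\in L^6$, the terms $\D_2Q_1$ and $\D_3Q_2$ are bounded in $\nn\cdot_{3/2}$. Lemma 4.5(a) gives
\[
\nn{T_+}_0+\nn{q_+}_0\lesssim1 .
\]

\head{Estimates about $v'_+$.} We have $\langle v\otimes v\rangle_{-1-2\eta}+[F_0]_{-6/5}\lesssim1$. By Lemma 4.5(a), (b) and (\ref{wstar}),
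\[
\nn{v'_+-\lambda v^*}_{-3\eta}\lesssim1 .
\]
For the vertical velocity, expand $v\otimes v$:
\begin{align*}
W(v'_+)-\lambda w^*={}&-\Ss(v^b\otimes v^b)+\K(w-\lambda w^*)+\lambda(\K w^*-w^*)\\
&-\Ss\big((v'+v'')\odot v^b+u\otimes u\big)+W\big(e^{tL_1}v^\flat-\D F_0\big).
\end{align*}
The first three terms are estimated by Proposition 7.3. By Lemma 4.5, the fourth is bounded in $[\cdot]_{-3/5-\eta}$ and the fifth in $[\cdot]_{-1/5}$. Thus
\[
[W(v'_+)-\lambda w^*]_{\alpha_1}\lesssim1 .
\]

\head{The fixed point.} In each of these four estimates, the exponent exceeds the corresponding exponent in (\ref{norm}) by at least $\delta^2/8$. The map is polynomial, and each of its nonconstant terms was estimated by linear or multilinear bounds. The difference of two elements of $\mathcal X_\lambda$ satisfies the same bounds as the unknowns, multiplied by their distance. Hence the image of $\mathcal X_\lambda$ lies within distance $Ct_0^{\delta^2/16}$ of the center, and the Lipschitz constant is at most $Ct_0^{\delta^2/16}$. For small $t_0$, independent of $\lambda$, we obtain a fixed point, and with it $U^\lambda=(v,T,q)$.

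\head{The energy class.} Since $|v^b|_2\le|v^\sharp|_2$, (\ref{vest}) gives
\[
|U^\lambda|_2\lesssim t^{-1/12-\eta/2},\qquad|v|_\infty+|W(v)|_\infty\lesssim t^{-1/3}.
\]
As $\frac13+\frac1{12}+\frac\eta2<\frac12$, all the fluxes in (\ref{cons}) belong to $L^2((0,t_0)\times\Omega)$. So do $(1+aq)T$ and $(1+aq)W(v)$. Thus $U^\lambda$ is given by Duhamel's formula with datum $U_0\in H$ and a source in $L^2(0,t_0;V')$. By the linear theory, $U^\lambda\in C([0,t_0];H)\cap L^2(0,t_0;V)$, and it solves (IBVP) weakly on $[0,t_0]$. Since $U^\lambda(t_0)\in V$, Lemma 4.1 continues it for all time.

\head{The solutions are distinct.} Let $v^\lambda$ be the velocity of $U^\lambda$. By (\ref{vest}) and the definition of $\mathcal X_\lambda$,
\[
t^{1/3}|W(v^\lambda)-\lambda w^*|_\infty\to0\qquad\mbox{as }t\to0 .
\]
By (\ref{low}), the restriction of $v^\lambda$ to any interval $(0,t)$ determines $\lambda$. Finally, smooth elements are dense in $H\cap L^p$, so (\ref{Lp}) gives the density assertion. \hfill$\Box$

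\section{The attraction of weak solutions}

\noindent{\bf Proof of Proposition 3.4.}\quad Let $U$ be a weak solution with $|U_0|_2\le R$. By (\ref{en}), $\int_0^1\|U\|_V^2\,dt\le C(R)$. So there is $t_1\in(0,1)$ with $\|U(t_1)\|_V^2\le C(R)$. By (\ref{ws}), $U(t)=S(t-t_1)U(t_1)$ for $t\ge1$. The points $U(t_1)$ lie in a bounded subset of $V$ that depends only on $R$, and this set is attracted by $\mathcal A$ according to Lemma 4.1. \hfill$\Box$

\begin{thebibliography}{99}\small
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022), 415--455.
\bibitem{BGV} N. Berline, E. Getzler, M. Vergne, Heat Kernels and Dirac Operators, Springer, 1992.
\bibitem{BI} T. Binz, Y. Iida, Uniqueness of weak solutions to the primitive equations in some anisotropic spaces, arXiv:2309.03443.
\bibitem{BCC} P. Bonicatto, G. Ciampa, G. Crippa, Weak and parabolic solutions of advection--diffusion equations with rough velocity fields, J. Evol. Equ. 24 (2024).
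\bibitem{BMT} D. W. Boutros, S. Markfelder, E. S. Titi, Nonuniqueness of generalised weak solutions to the primitive and Prandtl equations, arXiv:2305.14505.
\bibitem{BGMR} D. Bresch, F. Guill\'en-Gonz\'alez, N. Masmoudi, M. A. Rodr\'{\i}guez-Bellido, On the uniqueness of weak solutions of the two-dimensional primitive equations, Differential Integral Equations 16 (2003), 77--94.
\bibitem{CT} C. Cao, E. S. Titi, Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics, Ann. of Math. 166 (2007), 245--267.
\bibitem{CP} M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.
\bibitem{GG} Y. Giga, M. Gries, M. Hieber, A. Hussein, T. Kashiwabara, The hydrostatic Stokes semigroup and well-posedness of the primitive equations on spaces of bounded functions, J. Funct. Anal. 279 (2020).
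\bibitem{GH0} B. Guo, D. Huang, Existence of weak solutions and trajectory attractors for the moist atmospheric equations in geophysics, J. Math. Phys. 47 (2006).
\bibitem{GH} B. Guo, D. Huang, Long-time dynamics for the 3-D viscous primitive equations of large-scale moist atmosphere, arXiv:math/0701599; see also J. Differential Equations 251 (2011), 457--491.
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.
\bibitem{JS} H. Jia, V. \v Sver\'ak, Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?, J. Funct. Anal. 268 (2015), 3734--3766.
\bibitem{KPRZ} I. Kukavica, Y. Pei, W. Rusin, M. Ziane, Primitive equations with continuous initial data, Nonlinearity 27 (2014), 1135--1155.
\bibitem{LLTW} J. Li, L. Liu, E. S. Titi, D. Wang, Uniqueness of Leray--Hopf weak solutions to the two-dimensional viscous primitive equations, arXiv:2610.11339.
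\bibitem{LT} J. Li, E. S. Titi, Existence and uniqueness of weak solutions to viscous primitive equations for a certain class of discontinuous initial data, SIAM J. Math. Anal. 49 (2017), 1--28.
\bibitem{LTW} J.-L. Lions, R. Temam, S. Wang, New formulations of the primitive equations of atmosphere and applications, Nonlinearity 5 (1992), 237--288.
\bibitem{TM} T. Tachim Medjo, On the uniqueness of $z$-weak solutions of the three-dimensional primitive equations of the ocean, Nonlinear Anal. Real World Appl. 11 (2010), 1413--1421.
\bibitem{YL} B. You, F. Li, Global and exponential attractors of the three dimensional viscous primitive equations of large-scale moist atmosphere, arXiv:1610.07283.
\bibitem{Z} G. Zhou, Finite dimensionality of global attractor for the solutions to 3D viscous primitive equations of large-scale moist atmosphere, arXiv:1610.07597.
\bibitem{ZG} G. Zhou, Y. Guo, The global attractor for the 3-D viscous primitive equations of large-scale moist atmosphere, arXiv:1609.04110.
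\end{thebibliography}

\end{document}
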